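# Subvarieties of small codimension in Grassmannians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth subvariety of codimension $r$ in the Grassmannian $Gr(k,m)$, with $m-k\ge Cr^2\log 2r$ for an absolute constant $C$. We show that if $K_X=\mathcal O_X(-i)$ with $i\ge k-2$, then $X$ is the zero scheme of a section of a homogeneous bundle of rank $r$. In this range of codimension, this proves the Grassmannian form of Hartshorne's conjecture for all subvarieties of $Gr(2,m)$ not of general type, and for all Fano subvarieties of $Gr(3,m)$.

## Introduction

Let $V$ be a complex vector space of dimension $m$, and let $G=Gr(k,m)$ be the Grassmannian of its $k$-dimensional subspaces. Put $N=m-k$. Let $U$ be the dual of the tautological subbundle, so that $\mathcal O(1)=\det U$. Let $X\subset G$ be smooth and connected of codimension $r$, with normal bundle $\mathcal N$.

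For $k=1$ and $3r<N$, Hartshorne [8] conjectured that $X$ is a complete intersection. For $k\ge2$ there are other examples, such as isotropic Grassmannians and varieties of linear spaces on hypersurfaces. So the statement has to be changed.

**Definition.** A *Schur bundle* is a direct sum of Schur powers $\Sigma^\lambda U$, where the $\lambda$ are nonempty partitions.

**Conjecture** (Hartshorne's conjecture for Grassmannians). *If $3r<N$, then $X$ is the zero scheme of a section of a Schur bundle of rank $r$.*

Taken for all $k$, this is equivalent to the original conjecture (Remark 2).

For $k\ge2$, earlier work is mostly in codimension two. Barth and Van de Ven [3] treat subvarieties of low degree, and Halic [7] gives complete intersection criteria in rational homogeneous varieties. Arrondo and Fania [1] classify the codimension two subvarieties of $Gr(2,5)$ not of general type. These are complete intersections or zero loci of twists of $U$. Benoist and Voisin [4] deduce the codimension two case, for large $k$ and $N$, from the conjecture on projective space.

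For $k=1$, Ballico and Chiantini [2] settle codimension two when $X$ is not of general type. In arbitrary codimension, the known cases include equations of small degree [5], quadratic equations [10], and degree less than the dimension [19].

By Sommese [18], $H^j(G,\mathbb Z)\to H^j(X,\mathbb Z)$ is an isomorphism for $j<m-2r$. So in small codimension the Chern classes of $\mathcal N$ come from $G$, and $\det\mathcal N=\mathcal O_X(c)$ for an integer $c$. Thus $K_X=\mathcal O_X(c-m)$.

**Main Theorem.** *There is an absolute constant $C$ with the following property. If $N\ge Cr^2\log 2r$ and $c\le N+2$, then $X$ is the zero scheme of a section of a Schur bundle of rank $r$. If moreover $k>r$, then $X$ is a complete intersection of $r$ hypersurfaces of $G$.*

**Corollary.** *Let $m-2\ge Cr^2\log 2r$. A smooth connected subvariety of codimension $r$ in $Gr(2,m)$ is either of general type, or the zero scheme of a section of a rank $r$ bundle $\bigoplus_i(\operatorname{Sym}^{p_i}U)(q_i)$.*

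**Remark 1.** The condition on $c$ says that $K_X=\mathcal O_X(-i)$ with $i\ge k-2$. No bound is assumed on the degree or on the equations of $X$, and $C$ does not depend on $k$. We do not obtain the whole Conjecture. The bound $3r<N$ is not reached, and the case $i<k-2$ is not treated.

In §1 and §2 we prove the case $k=1$, which starts the induction. We also prove a criterion that applies to singular varieties. In §3 we pull $X$ back to a product of two projective spaces. The criterion shows that all fibers of one projection are complete intersections, and the other projection shows that their equations form split bundles. In §4 we give an application to vector bundles.

## §1 Numerical Results

In this section $X\subset\mathbb P^N$ is smooth, connected and nondegenerate, of dimension $n$, codimension $r\ge2$ and degree $d$. We assume
$$c\le N+2,\qquad n\ge C_0r^2\log 2r,$$
where $C_0$ is a large absolute constant. All implied constants are absolute, and $o(1)$ tends to $0$ uniformly as $C_0\to\infty$. In particular $r^2\log n/n=o(1)$.

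By Larsen [11], $\pi_j(\mathbb P^N,X)=0$ for $j\le n-r+1$. So, with $H$ the hyperplane class,
$$c(\mathcal N)=\prod_{i=1}^r(1+a_iH),$$
where $\prod(x-a_i)\in\mathbb Z[x]$. We call the complex numbers $a_i$ the *roots*. Their sum is $c$. Their product is $d$, by the self-intersection formula.

Put $B_T(z)=\prod_{s=1}^T(1+z/s)$ and $a_I=\sum_{i\in I}a_i$. By Riemann–Roch, $\chi(\mathcal O_X(t))$ is the coefficient of $H^N$ in
$$e^{tH}\Big(\frac H{1-e^{-H}}\Big)^{N+1}\prod_i(1-e^{-a_iH}).$$
Hence
$$\chi(\mathcal O_X(t))=\sum_{I\subseteq\{1,\dots,r\}}(-1)^{|I|}B_N(t-a_I).\tag1$$

First we locate the roots. We use the Lefschetz theory of a projective bundle, as Bloch and Gieseker do [6], and then the sign-change argument behind Schoenberg's sector theorem [17]. For the link between Hodge–Riemann relations and Toeplitz matrices, see [13].

**Lemma 1.** *Every root satisfies $a_i\ne1$ and $|\arg(a_i-1)|\le(r-1)\pi/n$.*

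*Proof.* The bundle $E=\mathcal N(-1)$ is generated by the sections coming from points of $\mathbb P^N$. The section given by $p$ vanishes at those points whose embedded tangent space contains $p$. Since $3n>2(N-2)$, Zak's theorem says that the secant variety is $\mathbb P^N$. Since $N<2n+1$, so is the tangent variety, by Fulton–Hansen (see [12, §3.4] for both). So a general such section vanishes on a nonempty set of codimension $r$. Thus $c_r(E)\neq0$, and no root is $1$.

Fix a small rational $\epsilon>0$. Let $b_i=a_i-1+\epsilon$, and let $h_j$ be the complete symmetric functions of the $b_i$, with $h_j=0$ for $j<0$. We claim that all maximal minors of
$$\mathsf M=(h_{j-l})_{0\le l<r,\ 0\le j\le n}$$
are positive.

Restrict $E$ to a smooth linear section of dimension $n'$, where $1\le n'\le n$. On the bundle of rank one quotients of $E$, the class $\xi=c_1(\mathcal O(1))+\epsilon H$ is ample. The real subalgebra $R$ of cohomology generated by $H$ and $\xi$ has basis $H^l\xi^q$, with $l\le n'$ and $q<r$. Its Hilbert function is symmetric, so hard Lefschetz and the Lefschetz decomposition hold within $R$.

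For $i\le\min(r-1,n')$ we have $\dim R^i=i+1$. By the Hodge–Riemann relations, the form $\int\alpha\beta\,\xi^{n'+r-1-2i}$ on $R^i$ diagonalizes with signs $+,-,\dots,(-1)^i$. In the basis $H^l\xi^{i-l}$ its matrix is $(d\,h_{n'-l-l'})$. Reversing the columns, we see that the minor of $\mathsf M$ with rows $0,\dots,i$ and columns $n'-i,\dots,n'$ is positive.

Fekete's lemma [15, Ch. 2] says that all maximal minors of a matrix are positive if those with consecutive columns are positive and all maximal minors of the matrix without its last row are positive. Since also $h_0=1$, the claim follows by induction on the number of rows.

So no vector in the row space of $\mathsf M$ has $r+1$ entries of strictly alternating signs. Indeed, adjoining it as a row would give a nonzero minor of order $r+1$. The row space consists of the real solutions of the recurrence with characteristic roots $b_i$. Suppose some $b_i$ has argument $\varphi\in(0,\pi]$ with $n\varphi>(r-1)\pi$. For small general $\psi>0$, the solution $|b_i|^j\sin(j\varphi-\psi)$ has $r+1$ alternating entries. This is impossible. Now let $\epsilon\to0$. ∎

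Put
$$\eta=4r/n,\qquad \ell=\max(r,\lceil n^{1/4}\rceil),\qquad A=50\ell.$$
Then $\operatorname{Re}a_i>1$, $|\operatorname{Im}a_i|\le\eta\operatorname{Re}a_i$ and $\sum|a_i|\le2n$. Also $\eta A\log N=o(1)$.

We need one estimate. For $0<\operatorname{Re}w<T+1$, let $\beta_T(w)=\int_0^1y^{w-1}(1-y)^{T-w}dy$. The reflection formula gives $B_T(-w)=\pi^{-1}\sin(\pi w)\beta_T(w)$. So
$$|B_T(-w)|\le\pi^{-1}\exp(\pi|\operatorname{Im}w|)\,\beta_T(\operatorname{Re}w).\tag2$$
On $(0,T+1)$ the function $\beta_T$ is log-convex and symmetric about the midpoint.

The next lemma uses Schwarzenberger's integrality conditions.

**Lemma 2.** *If some root is not an integer, then some nonintegral root has real part at most $A$.*

*Proof.* Let $\sigma_T=\sum_i\binom{a_i}T$, so that $\operatorname{ch}\mathcal N=\sum_T\sigma_T(e^H-1)^T$. Let $u=\lfloor(n-r)/2\rfloor$. By Larsen's theorem, the inclusion $\mathbb P^u\subset\mathbb P^N$ is homotopic to a map into $X$. Pulling $\mathcal N$ back to the topological K-theory of $\mathbb P^u$ gives $\sigma_T\in\mathbb Z$ for $T\le u$.

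Next let $\theta=[\mathcal O_X(1)]-1\in K(X)$. Then $\chi(\theta^n)=d$, and $\chi(\theta^j)=0$ for $j>n$. The integrality of $\chi(\mathcal N\cdot\theta^{n-T})$ gives, by induction on $T$, that $\sigma_T\in\mathbb Z[1/d]$ for $T\le n$.

Let $f\in\mathbb Z[x]$ be the monic squarefree part of $\prod(x-a_i)$. Let $a$ be a nonintegral root, of multiplicity $\nu$, and put $\Delta=\nu f'(a)\ne0$. Let $g$ be an integer-valued polynomial. The sum of the values of $g(x)f(x)/(x-a)$ at the $a_i$ is $\Delta g(a)$. The polynomial $f(x)/(x-a)$ has degree less than $r$ and coefficients in $\mathbb Z[a]$. So $\Delta g(a)$ lies in $\mathbb Z[a]$ if $\deg g\le u-r+1$, and in $\mathbb Z[1/d][a]$ if $\deg g\le n-r+1$.

Take $T=n-r+1$, and write $T=T_1+T_2+T_3$ with $0\le T_j\le u-r+1$. Put $Q=T!/(T_1!T_2!T_3!)$. Then
$$Q\binom aT=\binom a{T_1}\binom{a-T_1}{T_2}\binom{a-T_1-T_2}{T_3}.$$
So both $Q$ and a power of $d$ multiply $\Delta^3\binom aT$ into $\mathbb Z[a]$. Let $M$ be the largest divisor of $Q$ whose prime factors divide $d$. Then
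$$\gamma=M\Delta^3\binom aT$$
is a nonzero algebraic integer.

Let $\omega$ be the number of primes dividing $d$. Then $\omega!\le d\le(2n/r)^r\le n^r$. Since $\omega!\ge(\omega/3)^\omega$, we get $\omega\le4\ell$. Now $Q$ is a product of two binomial coefficients, and a prime power dividing either is at most $n$. So $M\le n^{8\ell}$. Also $|\Delta|\le r(2n)^{r-1}\le n^{2r}$ and $\exp(\pi|\operatorname{Im}a|)\le n^r$.

Suppose all nonintegral roots have real part greater than $A$. Since $a$ has another conjugate, $A<\operatorname{Re}a<N+2-A$. So $\operatorname{Re}a+1$ lies between $47\ell$ and $T+1-47\ell$, and
$$\beta_T(\operatorname{Re}a+1)\le\beta_T(47\ell)\le\binom T{47\ell}^{-1}\le(47\ell/T)^{47\ell}\le n^{-47\ell/3}.$$
Since $\binom aT=\pm B_T(-a-1)$, estimate (2) gives $|\gamma|\le n^{15\ell-47\ell/3}<1$. The same bound holds for every conjugate of $\gamma$, a contradiction. ∎

**Lemma 3.** *Let $J\subsetneq\{1,\dots,r\}$, let $\mu=\min_{i\notin J}\operatorname{Re}a_i$, and let $t=\lceil\mu\rceil$. If $\mu\le A$, then*
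$$\operatorname{Re}\sum_{I\not\subseteq J}(-1)^{|I|+1}B_N(t-a_I)>0.$$

*Proof.* We have $2\le t\le A$. Put $\delta=t-\mu\in[0,1)$. For $I\not\subseteq J$, write $q=|I|$ and $z=t-a_I$. Then $\operatorname{Re}z\le\delta-(q-1)$.

*Case 1: $\operatorname{Re}z\ge-1/2$.* Here $q\le2$ and $|\operatorname{Im}z|\le\eta(A+1)=o(1/\log N)$. The product defining $B_N$ gives $B_N(z)=(1+o(1))B_N(\operatorname{Re}z)$. For $-1/2\le x\le1$, the value $B_N(x)$ lies between two positive constant multiples of $N^x$.

So the terms with $q=1$ have positive real part, and for one of them it is at least a constant times $N^\delta$. The terms with $q=2$ contribute $O(r^2N^{\delta-1})=o(N^\delta)$.

*Case 2: $x=-\operatorname{Re}z>1/2$.* Let $I'$ be the complement of $I$. Then
$$x\ge x_0:=\max(\tfrac12,\,q-1-\delta),\qquad N+1-x\ge\operatorname{Re}a_{I'}+1\ge r-q+1.$$
Put $x'=\min(x,N+1-x)$. Since $\operatorname{Im}a_I=-\operatorname{Im}a_{I'}$, we have $|\operatorname{Im}z|\le\eta(x'+t)$. By (2), $|B_N(z)|\le g(x')$, where $g(y)=e^{y/2}\beta_N(y)$. As $g$ is convex,
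$$|B_N(z)|\le g(x_0)+g(r-q+1)+g(\tfrac{N+1}2).$$

The integral defining $\beta_N$ gives $g(\frac{N+1}2)\le4\cdot2^{-(N+1)/2}$, and $g(y)\le\Gamma(y)(2/N)^y$ for $0<y\le r$. Now sum over $I$. The third terms give $o(1)$. The second terms give at most $\sum_l r^l(2/N)^{l+1}=o(1)$. The first terms give at most
$$O(rN^{-1/2})+O(r^2N^{\delta-1})+N^\delta\sum_{q\ge3}r^q(2/N)^{q-1}=o(N^\delta).$$
So the positive terms of Case 1 dominate. ∎

## §2 Complete Intersection Results

Now let $X\subset\mathbb P^N$ be a local complete intersection of pure codimension $r$, with $N>2r$. Assume that its nonsmooth locus has dimension less than $N-2r$. We say that a rank $s$ bundle $E$ on $X$ has roots $\alpha_1,\dots,\alpha_s$ if $c(E)=\prod(1+\alpha_iH)$ in $H^*(X,\mathbb C)$.

**Definition.** Let $F_1,\dots,F_j$ be forms of degrees $t_1,\dots,t_j$ vanishing on $X$. They are a *good sequence* if $\bigoplus\mathcal O_X(-t_i)\to\mathcal N^*$ is injective on every fiber.

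Let $Y$ be the scheme defined by a good sequence. Every component of $Y$ meets $X$ in dimension at least $N-2r$. So it contains a smooth point of $X$, and there $Y$ is smooth of codimension $j$. Hence $Y$ is a reduced complete intersection, and $Y=X$ if $j=r$. The conormal sheaf $E^*$ of $X$ in $Y$ is locally free of rank $s=r-j$.

The next lemma adapts Ran's method of multisecant lines [16] to lines in $Y$.

**Lemma 4.** *Let $j<r$, and let $F$ be a form of degree $t$ vanishing on $X$ but not on $Y$. Suppose that $E$ has roots $\alpha_1,\dots,\alpha_s$, none of which is a positive integer less than $t$. Suppose also that*
$$N-1-\sum t_i-t(s-1)\ge2r.$$
*Then $F_1,\dots,F_j,F$ is a good sequence.*

*Proof.* Choose $p\in Y$ with $F(p)\ne0$. Projection from $p$ identifies $\mathbb P^N\setminus\{p\}$ with the total space $L$ of $\mathcal O(1)$ on $\mathbb P^{N-1}$. Let $z$ be the fiber coordinate.

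The lines through $p$ contained in $Y$ form a subset $S\subset\mathbb P^{N-1}$ defined by $\sum t_i$ equations. Its components have dimension at least $N-1-\sum t_i\geq 2r$, so some of these lines meet $X$. Let $q$ be the greatest length of the intersection of one of them with $X$. Restricting $F$ to the line shows that $1\le q\le t$.

In the $q$-fold fiber product of $L|_S$ over $S$, consider the tuples $(z_1,\dots,z_q)$ whose divisor $\sum z_i$ on the line is contained in $X$. This locus is nonempty and finite over $S$. Near any finite subset of $X$, the ideal $\mathcal I_{X/Y}$ has $s$ generators. So the locus is locally defined by $sq$ equations. Let $Z$ be one of its reduced irreducible components. Then
$$\dim Z\ge N-1-\sum t_i-q(s-1)\ge2r,$$
and $\phi=z_1:Z\to X$ is finite.

On $Z\times_{\mathbb P^{N-1}}L$, the universal divisor has equation $\prod(z-z_i)$. So its ideal is isomorphic to $\mathcal O(-q)$. This ideal contains the ideal generated by $\mathcal I_{X/Y}$. By the maximality of $q$, the two agree on each line, and therefore they are equal. Pulling back along the section $z_1$ gives a surjection
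$$\phi^*E^*\to\phi^*\mathcal O(-q).$$
Thus $c_s(\phi^*E(-q))=0$, and so $\prod(\alpha_i-q)=0$. By hypothesis this forces $q=t$.

It follows that $F=F(p)\prod(z-z_i)$ on our lines. So the section of $E^*(t)$ given by $F$ has no zero on $\phi(Z)$. If it vanished anywhere, its zero set would have dimension at least $N-2r$ and would meet $\phi(Z)$. ∎

We now add equations one at a time. This scheme, with the equations supplied by Riemann–Roch and Kodaira vanishing, is also used in [19].

**Proposition 1.** *Suppose $\mathcal N$ has positive integral roots $a_1\le\dots\le a_r$, with $a_1+\dots+a_{r-1}\le N-1-2r$. Suppose each $h^0(\mathcal I_X(a_i))$ is at least its value for a complete intersection of type $(a_1,\dots,a_r)$. Then $X$ is a complete intersection of that type.*

*Proof.* Suppose we have a good sequence of degrees $a_1,\dots,a_j$, with $j<r$. A complete intersection of type $(a_1,\dots,a_r)$ has more equations of degree $a_{j+1}$ than one of type $(a_1,\dots,a_j)$. So some form of degree $a_{j+1}$ vanishes on $X$ but not on $Y$. The bundle $E$ has roots $a_{j+1},\dots,a_r$, and Lemma 4 extends the sequence. ∎

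**Theorem 2.** *Let $X\subset\mathbb P^N$ be smooth and connected, of codimension $r$ and dimension $n\ge C_0r^2\log 2r$. If $c\le N+2$, then $X$ is a complete intersection.*

*Proof.* Passing to the linear span lowers $N$, $r$ and $c$ by the same amount. So we may assume that $X$ is nondegenerate and $r\ge2$, and §1 applies. By Kodaira vanishing, $h^0(\mathcal O_X(t))$ is given by (1) for $t\ge2$.

Suppose some root is not an integer. Take a longest good sequence whose degrees are roots $a_i\le A$, indexed by a set $J$. The sequence may be empty. By Lemma 2, $\mu=\min_{i\notin J}\operatorname{Re}a_i\le A$. Put $t=\lceil\mu\rceil$.

The degrees of the equations of $Y$ add up to at most $rA\le N$. So its Hilbert function at $t$ is the part of (1) with $I\subseteq J$. By Lemma 3, this exceeds $h^0(\mathcal O_X(t))$. Hence some form of degree $t$ vanishes on $X$ but not on $Y$. No root of $E$ is an integer less than $t$, and $N-1-rA\ge2r$. Lemma 4 now extends the sequence. The new form gives a nowhere zero section of $E^*(t)$, so $t\le A$ is a root of $E$. This contradicts the choice of the sequence.

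So all the roots are integers, and they are at least $2$. By (1), $h^0(\mathcal O_X(t))$ agrees for $t\ge2$ with the Hilbert function of a complete intersection of type $(a_i)$. The $r-1$ smallest roots add up to at most $(1-1/r)(N+2)\le N-1-2r$. Apply Proposition 1. ∎

## §3 Main Results

We say a bundle on a subvariety of projective space *splits* if it is a direct sum of bundles $\mathcal O(b)$. We need two lemmas. The first is in the spirit of Faltings' criterion for complete intersections. The second is a form of the usual lifting argument from hypersurface sections.

**Lemma 5.** *Let $D\subset\mathbb P^e$ be a variety with $2\dim D-e\ge r$. Let $0\to K\to\bigoplus_{i=1}^\rho\mathcal O_D(b_i)\to Q\to0$ be an exact sequence of vector bundles, with $\rho\le r$. Then the sum of some of the $\mathcal O_D(b_i)$ maps isomorphically to $Q$. In particular $K$ and $Q$ split.*

*Proof.* The zero sets of $K\to\mathcal O(b_1)$ and $\mathcal O(b_1)\to Q$ are disjoint. If both were nonempty, their dimensions would add up to at least $2\dim D-\rho\ge e$, and they would meet. So one is empty. If the first is empty, the remaining summands map onto $Q$. If the second is empty, they map onto the vector bundle $Q/\mathcal O(b_1)$. In either case use induction on $\rho$. ∎

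**Lemma 6.** *Let $P\subset\mathbb P^M$ be an integral variety, and let $g_1,\dots,g_q$ be forms of positive degree. Suppose the scheme $D=P\cap V(g_1,\dots,g_q)$ is a smooth complete intersection in $\mathbb P^M$, of dimension $\dim P-q\ge2$. Then $P$ is a complete intersection. A vector bundle on $P$ which splits on $D$ splits on $P$.*

*Proof.* The variety $P$ is smooth along $D$. Let $\mathcal J$ be the ideal of $D$ in $P$. Then $\mathcal J^l/\mathcal J^{l+1}$ is a split bundle on $D$, with basis the monomials of degree $l$ in the $g_i$.

Let $f\in I_D$ have degree $t$. As $D$ is projectively normal, we can subtract elements of $(g_1,\dots,g_q)$ to move $f|_P$ successively into $\mathcal J^2,\mathcal J^3,\dots$. For $l>t$, the bundle $(\mathcal J^l/\mathcal J^{l+1})(t)$ has no sections. So the process ends with a form vanishing on $P$. Thus $I_D=I_P+(g_1,\dots,g_q)$.

Choose minimal generators of $I_D$ from among the $g_i$ and the forms in $I_P$. Their differentials are independent along $D$. So they consist of all the $g_i$ together with $\operatorname{codim}P$ forms in $I_P$. Every component of the scheme defined by the latter forms meets $D$, and near $D$ this scheme is smooth and equal to $P$. So it is a reduced complete intersection, equal to $P$.

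For the last statement it is now enough to pass from a hypersurface section $P''$ to a complete intersection $P'$, where $\dim P''\ge2$. If $E|_{P''}$ splits, its twists have no $H^1$. Since $H^1(E|_{P'}(t))=0$ for $t\ll0$, the restriction sequence gives this vanishing for all $t$. So the splitting extends to a map from a split bundle to $E|_{P'}$. Its determinant has no zero on the ample divisor $P''$, and hence no zero at all. ∎

**Proposition 2.** *Let $e=3r$ and $a\ge10r^2$. Let $W\subset\mathbb P^a\times\mathbb P^e$ be smooth and connected of codimension $r$, and suppose the Chern classes of its normal bundle $\mathcal N$ come from the product. For each projection, suppose the general fiber of $W$ over its image is a complete intersection. For the fibers lying in $\mathbb P^a$, suppose the degrees add up to at most $a+e+2$. Then $W$ is the zero scheme of $r$ bihomogeneous forms.*

*Proof.* Let $\pi:W\to\mathbb P^e$ be the projection. Let $B$ be its image, of codimension $s$, and let $(\alpha_1,\dots,\alpha_{r-s})$ be the type of a general fiber $W_b\subset\mathbb P^a$.

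On a general fiber, $\mathcal N$ is an extension of $\mathcal O^s$ by the normal bundle of the fiber. Since its Chern classes come from the product, $\mathcal N$ has roots $\alpha_1,\dots,\alpha_{r-s},0,\dots,0$ on *every* fiber. Considering $c_{r-s}$, we obtain:

$(*)$ On a closed subvariety of dimension at least $r$ of a fiber, $\mathcal N^*$ has no trivial subbundle of rank $s+1$.

*Step 1: $\pi$ has few critical points on each fiber.* Fix $b\in B$. For $w\in W_b$, let $K_w=\mathcal N_w^*\cap T_b^*\mathbb P^e$. This is the annihilator of the image of $d\pi_w$, so $\dim K_w\ge s$. Let $\Sigma\subset W_b$ be the closed set where $\dim K_w>s$. We claim $\dim\Sigma<e+2r=5r$.

Take general points $b_i\in B$ tending to $b$. Along $W_{b_i}$, the space $K_w$ is the conormal space of $B$ at $b_i$. We may assume these spaces converge to an $s$-dimensional space $K_0\subset T_b^*\mathbb P^e$. Let
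$$\Gamma=\{w\in W_b:K_0\subset K_w\}.$$
Each $W_{b_i}$ meets every $r$-plane in $\mathbb P^a$. By compactness so does $\Gamma$, and hence $\dim\Gamma\ge a-r$.

If $\dim\Sigma\ge e+2r$, then $\dim(\Sigma\cap\Gamma)\ge e+r$. For $w\in\Sigma\cap\Gamma$, the space $K_w$ contains some $K\supset K_0$ of dimension $s+1$. Such subspaces $K$ of $T^*_b\mathbb P^e$ form a projective space of dimension less than $e$. So a single $K$ lies in $K_w$ on a closed set of dimension at least $r$. This contradicts $(*)$.

*Step 2: $B$ is smooth, and every fiber is a complete intersection.* Near $W_b\setminus\Sigma$ the map $\pi$ has constant rank. So $W_b\setminus\Sigma$ is smooth of dimension $a-r+s$. Every component of $W_b$ has dimension at least $a-r$, so any two meet in dimension at least $a-2r>\dim\Sigma$. Hence $W_b$ is irreducible.

By the constant rank theorem, $\pi$ maps the germ of $W$ at a point of $W_b\setminus\Sigma$ onto a smooth germ $B_0$ at $b$. Since $W_b\setminus\Sigma$ is connected, $B_0$ does not depend on the point. Now let $b_i\to b$ be any sequence in $B$. Choose an $r$-plane disjoint from $\Sigma$, and points of $W_{b_i}$ on it. Their limit points lie in $W_b\setminus\Sigma$, so $b_i\in B_0$ for large $i$. Thus $B$ is smooth at $b$.

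It follows that $W\to B$ is flat. Each fiber is a local complete intersection in $\mathbb P^a$, smooth outside a set of dimension less than $5r$, and its normal bundle has roots $\alpha_i$. By semicontinuity, it has at least as many equations in each degree as the general fiber. Finally,
$$(1-1/r)(a+e+2)\le a-1-2r.$$
So by Proposition 1, every fiber is a complete intersection of type $(\alpha_i)$. If $s=r$, this just means $W=\mathbb P^a\times B$.

*Step 3: the equations of the fibers form split bundles.* By Step 2 and Grauert's theorem, the spaces $H^0(\mathcal I_{W_b}(t))$ form a vector bundle $\mathcal I_t$ on $B$. The map
$$\mathcal I_{t-1}\otimes H^0(\mathcal O_{\mathbb P^a}(1))\to\mathcal I_t$$
has constant rank. Its cokernel $\mathcal E_t$ is the bundle of minimal generators of degree $t$.

The equations of degree at most $t$ span a subbundle of the conormal bundle of $W$ in $\mathbb P^a\times B$. On each fiber it is $\bigoplus_{\alpha_i\le t}\mathcal O(-\alpha_i)$. So $\mathcal N^*$ has a filtration by subbundles, with quotients $\pi^*\mathcal N^*_{B/\mathbb P^e}$ and the bundles $\pi^*\mathcal E_t\otimes\mathcal O(-t,0)$.

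Let $D$ be a general nonempty fiber of the other projection, so that $D\subset B\subset\mathbb P^e$. It is a smooth complete intersection of dimension at least $2r$. The bundle $\mathcal N|_D$ is an extension of a trivial bundle by $\mathcal N_{D/\mathbb P^e}$. It splits, because $H^1(\mathcal O_D(t))=0$ for all $t$. Applying Lemma 5 repeatedly to the filtration, we see that each $\mathcal E_t|_D$ splits.

Apply Lemma 5 also to $\mathcal N^*_{D/\mathbb P^e}\to\mathcal N^*_{D/B}$. It shows that $q=\dim B-\dim D$ of the equations of $D$ define $D$ in $B$ near $D$. Their zero scheme in $B$ is connected, since $q<\dim B$. So it equals $D$. By Lemma 6, $B$ is a complete intersection and all the $\mathcal E_t$ split.

*Step 4: global equations.* Start with the $s$ equations of $B$. Suppose we have added bihomogeneous forms vanishing on $W$ which give, on every fiber, the minimal generators of degree less than $t$. Let $Y$ be the zero scheme of all the forms chosen so far. Then $\mathcal E_t$ embeds in the direct image of $\mathcal O_Y(t,0)$. A splitting $\mathcal E_t=\bigoplus\mathcal O_B(-\beta_i)$ therefore gives sections of $\mathcal O_Y(t,\beta_i)$. They vanish on $W$ and give the generators of degree $t$ on every fiber.

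These sections come from bihomogeneous forms. Indeed, the irrelevant locus in $\mathbb C^{a+1}\times\mathbb C^{e+1}$ has codimension $e+1\ge r+2$. So the equations of $Y$ define an affine complete intersection, in which that locus has codimension at least two, and regular functions extend across it.

In the end we have $r$ forms whose zero scheme contains $W$ and has the same fibers over $B$. Since $W$ is flat over $B$, the two schemes are equal. ∎

*Proof of Main Theorem.* Take $C\ge C_0+1$ large. We fix $N$ and use induction on $k$, for all codimensions up to $r$ at once. The case $k=1$ is Theorem 2. Let $k\ge2$.

Call a point of $V^k$ a *frame* if its entries are independent. The non-frames have codimension $N+1$. Let $Z\subset V^k$ be the closure of the set of frames spanning members of $X$. It is an integral cone of codimension $r$, stable under $GL_k$. We will show that it is a complete intersection.

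Two cones of codimension at most $r$ meet in codimension at most $2r\le N$. So any two subvarieties of codimension at most $r$ in $G$ meet. The same holds in $Gr(k-1,m-1)$ and in $\mathbb P^N$. In particular, smooth closed subschemes of such codimension are connected.

Let $\Omega_1\subset\mathbb P(V)$ and $\Omega_2\subset Gr(k-1,m)$ be the varieties of subspaces contained in some member of $X$. They are images of projective bundles over $X$, with fibers
$$X\cap Gr(k-1,V/v)\qquad\text{and}\qquad X\cap\mathbb P(V/\Lambda).$$
Over dense open sets $\Omega_i^\circ$ these fibers are smooth, of codimension $r_i=r-\operatorname{codim}\Omega_i$. On such a fiber, $\mathcal N$ is an extension of a trivial bundle by the normal bundle of the fiber. So the latter has determinant $\mathcal O(c)$. By induction, each such fiber is the zero scheme of a section of a Schur bundle of rank $r_i$.

Put $e=3r$ and $a=N-e$. Write $V=L_1\oplus\mathbb C[x]_{\le e+k-2}$, with $\dim L_1=a+1$, and let
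$$L_2=\{(h,xh,\dots,x^{k-2}h):\deg h\le e\}\subset V^{k-1}.$$
A nonzero element of $L_1$ and a nonzero element of $L_2$ together make a frame. So we get a morphism
$$f:\mathbb P^a\times\mathbb P^e\to G,\qquad f^*U=\mathcal O(1,0)\oplus\mathcal O(0,1)^{k-1}.$$

Move $L_1$ and $L_2$ by a general element of $GL(V)$. By Kleiman transversality, $W=f^{-1}(X)$ is smooth of codimension $r$, with normal bundle $f^*\mathcal N$. Since $2r\le e$, the argument with cones shows that $W$ is nonempty and connected. By Sommese's theorem, the Chern classes of its normal bundle come from the product.

The nonempty fibers of $Z$ over $V$ and over $V^{k-1}$ are cones of codimension at most $r$. So they meet $L_2\setminus0$ and $L_1\setminus0$ respectively. Hence the images of $W$ in $\mathbb P^a$ and $\mathbb P^e$ are the full preimages of $\Omega_1$ and $\Omega_2$. By Kleiman transversality again, these have the same codimensions as the $\Omega_i$, and their general points lie over $\Omega_i^\circ$.

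So a general fiber of either projection has codimension $r_i$, and it is the zero scheme of a section of the pullback of a rank $r_i$ Schur bundle. That pullback splits, so the fiber is a complete intersection. For the fibers in $\mathbb P^a$, the degrees add up to $c\le a+e+2$. By Proposition 2, $W$ is defined by $r$ bihomogeneous forms.

Let $L\subset L_1\times L_2$ be a general subspace of dimension $e+1$. It meets $L_1\times0$ and $0\times L_2$ only at the origin. So $\mathbb P(Z)\cap\mathbb P(L)$ is defined in $\mathbb P(L)$ by these $r$ forms. By Bertini it is smooth, of dimension $2r$. By Lemma 6, $\mathbb P(Z)$ is a complete intersection in $\mathbb P(V^k)$.

Let $I$ be its ideal, and let $\mathfrak m$ be the ideal of the origin. As $GL_k$ is reductive, $\mathfrak mI$ has a stable complement $R$ in $I$. This is a polynomial representation of dimension $r$, without invariants, and it generates $I$. The equivariant evaluation map $V^k\to R^*$ descends to a section of a rank $r$ Schur bundle on $G$, with zero scheme $X$.

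Finally, if $k>r$, every representation of $GL_k$ of dimension $r$ is a sum of characters. So the bundle is a sum of line bundles. ∎

**Remark 2.** A general linear $\mathbb P^N\subset\mathbb P(V^k)$ consists of frames, and meets $\mathbb P(Z)$ in a smooth variety $D$ of codimension $r$. By the last part of the proof, $X$ is the zero scheme of a section of a rank $r$ Schur bundle as soon as $D$ is a complete intersection. So Hartshorne's conjecture implies the Conjecture of the introduction. However, $K_D=\mathcal O_D(kc-N-1)$. So $D$ may well be of general type, and Theorem 2 cannot be applied to it directly. This is why Proposition 2 is needed.

## §4 A Result on Vector Bundles

Muñoz, Occhetta and Solá Conde [14] classified the rank two Fano bundles on Grassmannians of lines. The Main Theorem gives a related statement in any small rank.

**Theorem 3.** *Let $E$ be a globally generated bundle of rank $r$ on $G$, with $N\ge Cr^2\log 2r$ and $c_1(E)\le N+2-r$. Then $E$ is the direct sum of a trivial bundle and a Schur bundle.*

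*Proof.* The bundle $E(1)$ is ample and globally generated. A general section vanishes on a smooth connected $X$ of codimension $r$, with $c=c_1(E)+r\le N+2$. By the Main Theorem, the variety $D\subset\mathbb P^N$ of Remark 2 is a complete intersection.

Let $E'$ be the pullback of $E$ to the set of frames in $\mathbb P(V^k)$. Then $E'|_D$ is a twist of the normal bundle of $D$, so it splits. By Lemma 6, $E'$ splits on $\mathbb P^N$.

Line bundles on $\mathbb P^N$ have no $H^1$, so the splitting lifts to the formal neighborhood of $\mathbb P^N$. By Grothendieck's Lefschetz condition [9, Ch. IV], formal sections of a vector bundle along a linear space of positive dimension extend to a Zariski neighborhood. So $E'$ splits on such a neighborhood, whose complement has codimension at least two.

Hence the sections of the pullback of $E$ to the frames in $V^k$ form a free graded $\mathbb C[V^k]$-module $M$. It carries a compatible action of $GL_k$. A stable complement of $\mathfrak mM$ in $M$ exhibits $E$ as the bundle associated with a representation of $GL_k$. By Borel–Weil, the irreducible bundles of this kind which have sections are the $\Sigma^\lambda U$, with $\lambda$ a possibly empty partition. ∎
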